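\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem*{teorema}{Theorem}
\newtheorem*{teoA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{teoD}{Theorem D}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{quest}{Question}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cc}{\mathsf c}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\id}{id}

\title[Almost every wandering orbit]{Away from sinks, almost every wandering orbit converges to a quasi-attractor}
\author{Claude}
\date{Autonomous unpublished manuscript}

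\begin{document}

\begin{abstract}
We prove that, for a $C^1$-generic diffeomorphism of a closed manifold of any dimension, the $\omega$-limit set of Lebesgue almost every wandering point either is a quasi-attractor or meets the closure of the set of sinks. No hyperbolicity or domination is assumed. This is a version of Araujo's dichotomy in every dimension. It implies that every trapping region with countably many quasi-attractors contains a Milnor attractor.
\end{abstract}

\maketitle

\section{Introduction}

\subsubsection{} Where do most orbits of a generic diffeomorphism end up? On surfaces, Araujo's thesis \cite{A} gives an answer in terms of volume. A $C^1$-generic diffeomorphism has either infinitely many sinks, or finitely many hyperbolic attractors whose basins cover almost every point (see \cite{Po} on the status of the proof, which can be completed using \cite{PS}). This statement fails from dimension three on, since Bonatti, Li and Yang \cite{BLY} found locally generic diffeomorphisms with no attractor at all.

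The natural substitutes for attractors are Hurley's quasi-attractors \cite{H}. Bonatti and Crovisier \cite{BC} proved that, generically, they attract a \emph{residual} set of points. This says nothing about volume. Potrie \cite{Po} built examples without attractors whose quasi-attractor does attract almost every point. He pointed out that the same problem was open for the examples of \cite{BLY}, and asked whether a $C^1$-generic diffeomorphism always has an attractor in the sense of Milnor \cite{Mi}. The later results we know on basins and on finiteness of quasi-attractors assume some weak hyperbolicity \cite{AO,CPS,CYZ,CP}; see \cite{C} for a survey.

\subsubsection{} We obtain a statement about volume which needs no such assumption. A more precise version is in section \ref{ss.results}.

\begin{teorema}
A $C^1$-generic diffeomorphism of a closed manifold either has infinitely many sinks, or has the property that the $\omega$-limit set of Lebesgue almost every wandering point is a quasi-attractor.
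\end{teorema}

\subsubsection{} Connecting lemmas move one orbit, whereas we must move a definite volume of orbits with an arbitrarily small perturbation. We do this in three steps.

First we create the hyperbolicity which is not assumed. A perturbation at a tiny scale produces a family of short curves, each containing a Cantor set of dimension close to one along which the derivative is dominated. Next, a smaller perturbation forces \emph{every} one of these curves to contain a point which escapes to the desired region. Finally we act along the iterates of a wandering ball, and push a third of its volume onto escaping orbits. This last perturbation is small because the Cantor sets have almost full dimension.

\subsection{Some definitions and results which will be used}\label{ss.defs}

Throughout, $M$ is a closed connected Riemannian manifold of dimension $d\ge2$. (In dimension one, generic diffeomorphisms are Morse--Smale.)

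\subsubsection{} {\bf Chain recurrence.} We write $x\dashv y$ if, for every $\eps>0$, an $\eps$-pseudo-orbit of positive length goes from $x$ to $y$. The chain-recurrent set is $R(f)=\{x: x\dashv x\}$. A \emph{trapping region} is a non-empty open set $U$ with $f(\overline U)\subset U$. A \emph{quasi-attractor} is a chain-recurrence class which is an intersection of trapping regions. Equivalently, it is a class $Q$ such that $x\in Q$ and $x\dashv y$ imply $y\in Q$. By Conley's theorem, each $x\notin R(f)$ lies in $U\setminus f(\overline U)$ for some trapping region $U$.

The \emph{basin} of a compact invariant set is the set of points whose $\omega$-limit set it contains. As in \cite{Po}, a compact invariant subset of a chain-recurrence class is a \emph{Milnor attractor} if its basin has positive volume and every proper compact invariant subset has a basin of smaller volume.

\subsubsection{} {\bf Generic properties.} There is a residual set $\mathcal G_0\subset\Diff^1(M)$ whose elements satisfy the following.
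\begin{itemize}
\item[(G1)] Periodic points are hyperbolic, and $R(f)$ is the non-wandering set \cite{BC}.
\item[(G2)] If $p$ is periodic and $p\dashv y$, then $y$ is in the closure of the unstable manifold of the orbit of $p$ \cite{BC}.
\item[(G3)] Every ergodic measure is a weak limit of periodic measures whose supports converge to its support \cite{Ma,ABC}.
\end{itemize}

\subsubsection{} {\bf Other results.} We use Franks' lemma \cite{F}, the graph transform \cite{HPS}, Kirszbraun's extension theorem, the Lov\'asz local lemma \cite{AS}, and two further theorems.
\begin{itemize}
\item[-] \cite{Ka}. Let $\mu$ be a hyperbolic ergodic measure of a $C^2$ diffeomorphism. There is a hyperbolic periodic point of the same index whose stable manifold meets transversally the unstable manifolds of a set of points of positive measure.
\item[-] \cite[Lemma 3.7]{Ku}. Consider a homeomorphism of a finite-dimensional compact metric space whose periodic points form a zero-dimensional set. It has finite partitions of arbitrarily small diameter whose boundaries are null for every invariant measure.
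\end{itemize}

\subsubsection{} {\bf Conventions.} Small objects are handled in exponential charts, and the resulting errors tend to $0$ with the scale. For a linear isomorphism $A$, we denote by $s_1\ge\dots\ge s_d$ its singular values and by $m(A)=s_d$ its conorm. For a flag $V=(V_1\subset\dots\subset V_{d-1})$ we set
$$r_j(A,V)=m(A|V_j)\,/\,\|A/V_j\|,$$
where $A/V_j$ is the map induced on the quotients. This quantity is supermultiplicative along the images of the flag.

\subsection{Precise statement of results}\label{ss.results}

\begin{teoA}
There is a residual set $\mathcal G\subset\Diff^1(M)$ such that, for every $f\in\mathcal G$ and Lebesgue almost every $x\notin R(f)$, the set $\omega(x)$ either is a quasi-attractor or meets the closure of the set of sinks of $f$.
\end{teoA}

\begin{corB}
Let $f\in\mathcal G$ and let $U$ be a trapping region (possibly $M$) with finitely many sinks. Then $\omega(x)$ is a quasi-attractor for almost every $x\in U\setminus R(f)$. If $f$ contracts volume in $U$, this holds for almost every $x\in U$.
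\end{corB}

\begin{corC}
Let $f\in\mathcal G$ and let $U$ be a trapping region with at most countably many quasi-attractors. Then $U$ contains a Milnor attractor. If $U\neq M$ and $U$ contains only one quasi-attractor $Q$, then $Q$ is a Milnor attractor and $\omega(x)=Q$ for almost every $x\in U\setminus R(f)$.
\end{corC}

The diffeomorphisms of \cite[Theorems A and B]{BLY} have finitely many quasi-attractors. So, $C^1$-generically, each of these is a Milnor attractor.

Theorem A follows from a perturbation result. Fix an open set $O$ and a compact set $O'\subset O$. For a diffeomorphism $g$, let
$$K(g)=\{x:\ g^n(x)\notin O\text{ for all }n\ge0,\ \text{ and } x\dashv_g y\text{ for some }y\in O'\}.$$
This set is compact and forward invariant, and it varies upper semicontinuously with $g$ in the $C^0$ topology. By (G2),
\begin{equation}\label{e.hole}
W^u(p)\not\subset K(g)\quad\text{for every $g\in\mathcal G_0$ and every periodic point $p$.}
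\end{equation}

\begin{teoD}
Assume that all periodic points of $f$ are hyperbolic, and that every invariant measure on $K(f)$ has largest Lyapunov exponent at least $c>0$. Let $U$ be a trapping region and $W\subset U\setminus f(\overline U)$ a closed ball with $\Leb(K(f)\cap W)>0$. Then $f$ is a $C^1$-limit of diffeomorphisms $g$ such that
$$\Leb(K(g)\cap W)\le\tfrac34\Leb(K(f)\cap W).$$
\end{teoD}

\subsection{Further remarks and some questions}

\subsubsection{} We do not answer Potrie's question completely. Corollary C reduces it to a topological one: a generic diffeomorphism without Milnor attractors would have no sinks, and uncountably many quasi-attractors in every trapping region.

\begin{quest}
Does a $C^1$-generic diffeomorphism without sinks have only countably many quasi-attractors?
\end{quest}

Theorem A also leaves out two sets of points, and our proof does not reach them. Near an accumulation of sinks there is no expansion to work with. For chain-recurrent points, the perturbations made at different times may overlap.

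\begin{quest}
Can either exception be removed?
\end{quest}

\subsubsection{} Several ingredients have antecedents.
\begin{itemize}
\item[-] Enlarging a Cantor set by a $C^1$-small change goes back to Bowen \cite{Bo}. Avila and Bochi \cite{AB} compress volume along towers, and perturbations along wandering orbits are central in \cite{BCW}.
\item[-] The function $F$ of section \ref{s.mech} is a variant of the width functions of Alberti, Cs\"ornyei and Preiss \cite{ACP}.
\item[-] Gaps between singular values created by noise are studied in \cite{BDQ}. Lemma \ref{l.forest} builds a dense forest in the sense of \cite{SW}.
\item[-] Perturbing along the most contracted direction (section \ref{ss.first}) is an idea from the closing lemma \cite{Pu}. Perturbations controlling all strong unstable leaves at once appear in \cite{CPS}.
\end{itemize}

\subsection{Organization of the paper}
Section \ref{s.mech} gives the mechanism which moves volume. Section \ref{s.constr} constructs the family of curves, and section \ref{s.escape} makes all of them escape. Section \ref{s.proof} applies the mechanism and proves the theorems.

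\section{A mechanism for enlarging sets which meet every curve}\label{s.mech}

A \emph{gauge} on $\RR^d$ consists of a linear form $u$ and a seminorm $\|\cdot\|$ whose kernel is spanned by a vector $\nu$ with $u(\nu)=1$. We call $\nu$ \emph{vertical}, write points as $u\nu+w$ with $w\in\ker u$, and set $|v|_*=|u(v)|+\|v\|$.

For small $\zeta$, a \emph{$\zeta$-slab} is a set $\Sigma=\{b_0(w)\le u\le b_1(w)\}$, where $b_0<b_1$ are $\zeta$-Lipschitz. Its \emph{height} is the function $H=b_1-b_0$. A \emph{crossing} is a Lipschitz path in $\Sigma$ from the lower face to the upper face. Given a Borel set $G$, the \emph{cost} of a path $z$ is
$$\int \Big(\mathbf 1_G(z)\,u(\dot z)^+ +\big(\|\dot z\|-u(\dot z)\big)^+\Big).$$
Thus a path pays for rising inside $G$ and for leaving the vertical cone. We say that $G$ is \emph{$\theta$-thick} if every crossing costs at least $\theta H(z(0))$. Three facts will be used.
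\begin{itemize}
\item[(S1)] We have $\int\|\dot z\|\le\text{cost}+u(\text{end})-u(\text{start})$. So a path joining the faces with cost at most $H$ has $\int\|\dot z\|\le3H$, and $H$ varies along it by a factor $1+O(\zeta)$.
\item[(S2)] A crossing contained in $G$ costs at least $H/2$. A $\theta$-thick set fills a proportion at least $\theta$ of each vertical crossing.
\item[(S3)] Thickness can be tested on crossings with $u(\dot z)\ge0$. Indeed, replacing $u(z)$ by its running maximum does not increase the cost, and we may stop the new path at the upper face.
\end{itemize}

\begin{lema}\label{l.boost}
There is an absolute constant $C_0$ with the following property. Let $0<a\le 1/(2C_0)$ and $\zeta\le a/C_0$. Let $g$ be a bi-Lipschitz map from a $\zeta$-slab $\Sigma'$, with gauge $(u',\|\cdot\|')$, onto a $\zeta$-slab $\Sigma$, respecting the faces. Assume that, for all $v=y_1-y_2$ and $\bar v=g(y_1)-g(y_2)$,
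\begin{equation}\label{e.step}
|u(\bar v)-u'(v)|\le\zeta|v|'_*,\qquad \|\bar v\|\le(1-C_0a)\|v\|'+\zeta|v|'_* .
\end{equation}
Let $G\subset\Sigma$ be $\theta$-thick, with $\theta\le1/2$. Then there is a homeomorphism $\psi=\id+\phi\nu$ of $\Sigma$, where $\phi$ vanishes on the faces and is $10a$-Lipschitz for $|\cdot|_*$, such that $(\psi\circ g)^{-1}(G)$ is $(1+a/4)\theta$-thick.
\end{lema}

\begin{proof}
Let $F(y)$ be the infimum of the costs of paths in $\RR^d$ from the lower face to $y$. It is $1$-Lipschitz for $|\cdot|_*$. Along any path, $\dot F$ is almost everywhere at most the integrand of the cost. By (S1), $F\ge\theta_1H$ on the upper face, where $\theta_1=(1-10\zeta)\theta$. So
$$\varphi=\min(F,\theta_1H)-\theta_1(u-b_0)$$
is $2$-Lipschitz and vanishes on both faces. Define $\psi$ by $\psi^{-1}=\id+a\varphi\nu$.

Let $z'$ be a crossing of $\Sigma'$ of cost at most its height, with $p:=u'(\dot z')\ge0$. Put $n=\|\dot z'\|'$ and let $I'$ be the integrand of its cost for $(\psi g)^{-1}(G)$. Follow $z=\psi g(z')$ until the first time when $F=\theta_1H$. Up to that time, \eqref{e.step} gives
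\begin{gather*}
\|\dot z\|\le(1-C_0a)n+\zeta(p+n),\qquad u(\dot z)=p+O(a(p+n)),\\
(1-a\theta_1)\,u(\dot z)+a\dot F=p+O(\zeta(p+n)).
\end{gather*}
We claim that $(1+a-a\theta_1)\dot F\le(1+O(\zeta))I'$.

Suppose first that $z\in G$, so that $I'=\max(p,n)$. If $u(\dot z)\ge\|\dot z\|$, then $\dot F\le u(\dot z)$ and the claim follows from the last identity. Otherwise $\dot F\le\|\dot z\|+u(\dot z)^-\le(1-C_0a+O(a))I'\le(1-a)I'$.

Suppose now that $z\notin G$. Then $\dot F\le\big(n-p-C_0an+O(a(p+n))\big)^+$. This is positive only if $p\le2n$, and then it is at most $(n-p-an)^+\le(1-a)I'$. The claim is proved.

Integrating, the cost of $z'$ is at least $(1+a/2)(1-O(\zeta))\theta H$. By \eqref{e.step} and (S1), the heights of the two slabs along these paths agree up to a factor $1+O(\zeta)$. We conclude by (S3).
\end{proof}

Hence $k$ successive applications turn thickness $\theta$ into thickness $\min\big(\frac12,(1+a/4)^k\theta\big)$.

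\section{Construction of the perturbation}\label{s.constr}

From now on $f$ is as in Theorem D. Fix $\Lambda\ge2$ bounding $\|Dg^{\pm1}\|$ for all $g$ near $f$, and put $\lambda=c/10$.

Given constants $\alpha\ll\beta$, a \emph{box} is a set
$$Q=\{|y_1|\le\ell,\ \max_{i>1}|y_i|\le\beta\ell\}$$
in a small orthonormal chart. We write $\ell=\ell(Q)$, and denote by $e(Q)$ the first basis vector and by $V(Q)$ the coordinate flag. Replacing $\beta$ by $t\beta$ gives the set $tQ$. A \emph{curve of $Q$} is a graph over $[-\ell,\ell]$ which is $\alpha$-Lipschitz and contained in $Q$. A \emph{slice} of $Q$ is a set $Q\cap\{y_1\in I\}$, where $I$ is an interval.

\begin{prop}\label{p.boxes}
Let $\eps,\varrho>0$ be small. There are $\gamma\in(0,\min(\eps,\lambda))$, an arbitrarily large $T$, constants $\alpha,\beta,C$, and an open set $M_0$ visited infinitely often by almost every point of $K(f)$, with the following property.

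Let $U'$ be a trapping region, $\xi>0$ be small, and $\delta>0$ be small enough. Then there are:
\begin{itemize}
\item[-] a non-empty open set $\cU$ of diffeomorphisms which are $O(\eps)$-close to $f$ in the $C^1$ topology, $C\delta$-close in the $C^0$ topology, and $\xi$-close in the $C^1$ topology outside a given neighborhood of $\overline{U'}$;
\item[-] finitely many disjoint \emph{marked balls}, each with an orthonormal frame and a \emph{type} in $\{0,\dots,d-1\}$;
\item[-] finitely many boxes, with $\ell\le C\delta$. Each lies in the concentric half of a marked ball, inherits its type, and has its axis at angle at least $1/(3d)$ from the hyperplanes of the frame.
\end{itemize}
Some boxes are \emph{terminal}; these are disjoint from $K(h)$ for all $h\in\cU$. Every other box $Q$ has a family of disjoint slices. Each slice $D$ has a time $n\in[T,6T]$, linear maps $A_0,\dots,A_{n-1}$ with product $P$, and a family of disjoint boxes $Q'$, its \emph{successors}. These have a common type, a common length $\ell'$ and the flag $PV(Q)$. Writing $e=e(Q)$ and $\ell=\ell(Q)$, for every $h\in\cU$:
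\begin{itemize}
\item[(B1)] For $0\le s<n$, the map $h-A_s$ is $\xi$-Lipschitz on $h^s(D)$. For $0<s<n$, this set is disjoint from the closed marked balls.
\item[(B2)] $r_j(P,V(Q))\ge e^{\gamma n}$ for all $j$, $|Pe|\ge e^{\lambda n}$, and $\ell/C\le\ell'/|Pe|\le e^{-\lambda n}\ell$.
\item[(B3)] For each type, the sum of $\ell'/|Pe|$ over the slices with successors of that type is at least $e^{-\varrho\gamma T}\ell$.
\item[(B4)] The successors lie strictly between the images of the two ends of $D$. For every curve $\Gamma$ of $Q$, the set $h^n(\Gamma\cap D)$ contains a curve of some successor $Q'$, lying in $\frac13Q'$.
\item[(B5)] Each point of $M_0\cap U'$ has a neighborhood, independent of $\delta$, with this property for small $\delta$. For each direction there are $H_0>0$ and disjoint boxes $Q$ with $H_0\le C\ell(Q)$, such that every segment of that direction and of length $H_0$ in the neighborhood contains a curve of one of them, lying in $\frac13Q$.
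\end{itemize}
\end{prop}

The essential point is that the loss $\varrho\gamma$ in (B3) is much smaller than the rate of domination $\gamma$.

\subsection{Creating domination at a small cost}

\begin{lema}\label{l.random}
There is $b>0$ such that, for arbitrarily large $m$, there are $\tau>0$ and a finitely supported symmetric law $\pi$ on $[-\eps,\eps]$ with the following property. Let $S_0,\dots,S_{m-1}$ be random matrices such that the entries of the $S_i-I$ are independent with law $\pi$. Let $\|A_i^{\pm1}\|\le\Lambda$ for $i<m$, let $A_m$ be any invertible matrix, and let $V$ be a flag. Then, with probability at least $e^{-\varrho bm}$:
\begin{itemize}
\item[-] $P=A_mA_{m-1}S_{m-1}\cdots A_0S_0$ satisfies $r_j(P,V)\ge e^{bm}$ for all $j$, and $\|P|V_1\|\ge\Lambda^{-3m}\|A_m\|$;
\item[-] for $1\le i<m$, the line $A_{i-1}S_{i-1}\cdots A_0S_0V_1$ makes an angle at least $\tau$ with the coordinate hyperplanes.
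\end{itemize}
\end{lema}

\begin{proof}
For an invertible $A$, put $t_j=|\det(A|V_j)|/\|\wedge^jA\|$. Then
\begin{equation}\label{e.gap}
t_j^2\,s_j/s_{j+1}\le r_j(A,V)\le s_j/s_{j+1}.
\end{equation}
Moreover $t_j$ is at least the modulus of the scalar product between the unit $j$-vector of $V_j$ and the unit $j$-vector most expanded by $A$.

We first let the entries be Gaussian with a small standard deviation $\eta$. Consider a product $X$ of $m_0$ consecutive factors $A_iS_i$, and fix $j$. We claim that, with probability at least $\frac14e^{-O(\eta^4m_0)}$, all these $S_i$ are $\eps/2$-close to $I$ and $s_j(X)/s_{j+1}(X)\ge c_d\,e^{\eta^3m_0}$. Here $c_d>0$ depends only on $d$.

All the $S_i$ are $\eps/4$-close to $I$ with probability at least $e^{-\eta^4m_0}$. By \eqref{e.gap}, a uniformly random $j$-plane has $r_j\ge c_d$ with probability at least $1/2$. So for some fixed plane, both things happen on an event $\mathcal E$ of probability at least $\frac12e^{-\eta^4m_0}$. Let $U_i$ be the image of this plane just before $S_i$ acts. Let $D_i$ be the identity on $U_i$ and multiplication by $e^{-\eta^3}$ on $U_i^\perp$. Replacing each $S_i$ by $S_iD_i$ keeps the planes $U_i$ and multiplies $r_j$ by $e^{\eta^3m_0}$.

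Given the past, $S_iD_i$ is Gaussian. Its mean has moved by $O(\eta^2)$ standard deviations and its covariance by a factor $1+O(\eta^3)$. So its density with respect to the law of $S_i$ has second moment $1+O(\eta^4)$. By the Cauchy--Schwarz inequality, the image of $\mathcal E$ has probability at least $\mathbb P(\mathcal E)^2e^{-O(\eta^4m_0)}$. With \eqref{e.gap}, this proves the claim.

Now take $m=(d-1)(m_0+1)+1$. Split $P$ into $d-1$ such products, one for each $j$, followed by $A_m$, with one spare factor before each of these $d$ pieces. Condition on the event of the claim for the $d-1$ products. The scalar products above are non-zero polynomials in the spare matrix, and they range over a compact family. So each spare matrix in turn, with probability at least $1/2$, is $\eps/2$-close to $I$ and makes all the $t_j$ of the next piece larger than a constant independent of $m_0$.

By \eqref{e.gap} and supermultiplicativity, the first conclusion holds for $b=\eta^3/(2d)$ and large $m_0$. Its probability is at least $e^{-O(\eta^4m)}\ge 2e^{-\varrho bm}$ if $\eta$ is small. The second conclusion fails with probability tending uniformly to $0$ with $\tau$. Finally, $A_m$ entered only through unit $j$-vectors, so all these conditions are uniformly stable. We may therefore round the entries to a fine grid, replacing the large ones by $0$.
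\end{proof}

\subsection{Balls met by every segment}

\begin{lema}\label{l.forest}
Given $\kappa\in(0,1)$ and $q,r\ge1$, every large enough $k$ has the following property. Let $X_1,\dots,X_r\subset M$. Let $\sigma$ be a small function, bounded away from $0$, which varies by a factor at most $2$ on each ball $B(x,10^3k^q\sigma(x))$ meeting these sets. Then there are disjoint balls $B(y,\sigma(y))$, each with a label $i$ such that $y\in X_i$, which satisfy the following.

Suppose a geodesic segment through $x$, of length at most $k^q\sigma(x)$, passes within $\kappa\sigma(x)$ of $k$ points of $X_i$ which are $50\sigma(x)$ apart. Then it passes within $10\kappa\sigma(x)$ of the center of a ball labelled $i$.
\end{lema}

\begin{proof}
Take a maximal $\kappa\sigma$-separated subset of each $X_i$, and give all these points independent uniform ranks. Keep a point $y$ if it has the least rank among those within $4\sigma(y)$. The corresponding balls are disjoint. Each point is kept with probability at least some $p>0$ independent of $k$, and these events are independent for points $20\sigma$ apart.

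It suffices to treat segments whose ends lie in a fixed $\kappa\sigma$-net of $M$. For a given segment and label, the probability of failure is at most $(1-p)^k$. This event is independent of all but polynomially many (in $k$) of the others, so the local lemma applies.
\end{proof}

\subsection{A tower and a scale}

Fix $m$ large, and then $N$ much larger. Let $\Per_N$ be the finite set of points of period less than $N$. We blow these points up. Near each of them, add to a point $v\ne0$ of the chart the coordinates
$$\big(v/|v|,\ \log|v|\bmod t_0\big),$$
and take the closure. We get a finite-dimensional compact space $\hat M$ over $M$, to which $f$ lifts. If $t_0$ is rationally independent from the logarithm of the modulus of each eigenvalue at $\Per_N$, the added fibers contain no periodic point. Two points $x,y$ are close in $\hat M$ when $d(x,y)\ll d(x,\Per_N)$.

By Kulesza's theorem, $\hat M$ has a finite partition with null boundaries whose elements are disjoint from their first $N-1$ iterates. Go through the elements in turn, each time adding the points which are not within $N-1$ iterates of the set already built. This gives a set $\cB$ which every orbit visits with gaps in $[N,2N)$, and $\partial\cB$ is null for every invariant measure.

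Choose a continuous $\chi:\hat M\to[0,1]$, equal to $1$ near $\partial\cB$, whose integrals for invariant measures are all very small compared with $N^{-3}$. Call a point \emph{clean} if its $r$-neighborhood in $\hat M$ lies in $\cB$. For small $r$, every point close to $\cB$ either is clean or has $\chi=1$ nearby.

Consider sequences $x_{i+1}=f^{n_i}(x_i)$ over $K(f)$ with $n_i\in[N,3N]$. We claim that the sums
$$\sum_i\big(cn_i/2+6N\chi(x_i)\log\Lambda-\log\|Df^{n_i}(x_i)\|\big)$$
tend uniformly to $-\infty$ with their length. Indeed, for each $q$, long Birkhoff averages of $q^{-1}\log\|Df^q\|$ on $K(f)$ are at least $c-o(1)$. Each such norm is at most $\Lambda^{6N}$ times the product of the norms of the blocks it contains. It remains to take $q\gg N$ and to use the smallness of $\chi$.

So the maximum $\Phi(x_0)$ of these sums, including the empty one, is continuous. Extend $\Phi$ continuously to $\hat M$ and put
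$$\delta(x)=\delta\,e^{\Phi(x)}\,d(x,\Per_N)^{\vartheta},\qquad\vartheta=c/(100\log\Lambda).$$
(Omit the last factor if $\Per_N$ is empty.) For $x$ near $K(f)$ and $n\in[N,3N]$,
\begin{equation}\label{e.scale}
\|Df^n(x)\|\,\delta(x)\ \ge\ e^{cn/3}\Lambda^{6N\chi(x)}\,\delta(f^n(x)).
\end{equation}
We only work where $d(x,\Per_N)\ge\delta^{1+\vartheta/2}$. There $\delta(x)/d(x,\Per_N)\to0$ uniformly as $\delta\to0$. In the rest of this section, $o(1)$ refers to this limit.

\subsection{The perturbation}

Apply Lemma \ref{l.forest} to the function $\delta(\cdot)$, with $\kappa=1/100$, $q=2$ and each $X_i$ equal to this region. We obtain disjoint balls $B(z,\delta(z))$, and $L$ depending only on $d$, such that every segment of length $L\delta(x)$ through $x$ passes within $\delta(z)/5$ of the center of a ball with any prescribed label. A label specifies:
\begin{itemize}
\item[-] a frame, from a finite list such that every line makes an angle at least $1/(2d)$ with all the hyperplanes of some frame;
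\item[-] whether the ball is \emph{empty}, or \emph{full} with a vector $v=\pm\eps\delta(z)e_i$ along the frame, or \emph{marked} with a type (then $v=0$).
\end{itemize}
We only perturb in the full and marked balls which meet $\overline{U'}$ and whose center has its $r/2$-neighborhood in $\cB$. Only these will count as marked balls. The first $m$ iterates of these balls are pairwise disjoint.

Let $B=B(z,\delta(z))$ be one of them. We compose $f$ with maps supported in $B,f(B),\dots,f^{m-1}(B)$. The first one translates $\frac12B$ by $v$. Then, for each $i<m$, we apply on $f^i(\frac34B)$ the map
$$y\mapsto y+\sum_{k,l}\mu_{ikl}\,\varphi(y_l/\mu_{ikl})\,e_k,$$
cut off inside $f^i(B)$. Here $\varphi$ is smooth and periodic, with $|\varphi'|\le\eps$. It is affine with slope $t$ on an interval filling almost exactly a proportion $\pi(t)$ of the period, for each $t$ in the support of $\pi$.

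The numbers $\mu_{ikl}/\delta(z)$ are constants which decrease very fast in lexicographic order, and do not depend on $N$. They are so small that the cut-offs cost at most $\eps$ in the $C^1$ norm, and that the total displacement, pulled back to $B$, is at most $\eps\delta(z)/(100d)$. The resulting diffeomorphism $g$ is $O(\eps)$-close to $f$.

Take a segment of length $100^{-d}\delta(z)$ in $\frac12B$, transverse to the frame as above, and a flag starting with its direction. Select the slopes one after the other, from the largest scale to the smallest. Each value $t$ appears on a proportion almost $\pi(t)$, provided the segment stays transverse to the coordinate hyperplanes. So Lemma \ref{l.random} gives the following, for a constant $\mu_*>0$ independent of $N$ and for any $A_m$.
\begin{itemize}
\item[($*$)] A proportion at least $\frac12e^{-\varrho bm}$ of the segment is covered by disjoint subsegments of length at least $\mu_*\delta(z)$. On the $\mu_*\delta(z)$-neighborhood of each, the successive derivatives of $g$ equal, up to $o(1)$, matrices $A_iS_i$ satisfying the conclusion of Lemma \ref{l.random}.
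\end{itemize}

\subsection{Following a segment}\label{ss.follow}

Start with such a segment and flag in a ball $B(z,\delta(z))$ close to $K(f)$, where $z$ is $o(1)$-close to $\cB$. We allow two cases: the ball is perturbed, or it is empty and $\chi(z)=1$.

Let $n\in[N,3N]$ be the first time from $N$ on with $f^n(z)\in\cB$. Before time $n$, the segment meets no other perturbed ball or its iterates. This is because these balls lie deep inside $\cB$, whose return times are at least $N$. We call these $n$ iterates a \emph{block}.

In the first case, apply ($*$) with $A_m=Df^{n-m}(f^m(z))$. In the second, keep the whole segment, which is expanded by at least $\Lambda^{-6N}\|Df^n(z)\|$. By \eqref{e.scale}, and since $N\gg m$, each resulting segment has an image which is straight up to $o(1)$ and of length at least $e^{cn/4}\delta(f^n(z))$.

Cut this image into pieces of length $2L\delta(f^n(z))$. In each piece keep one new segment near the center of a ball. We use a full ball with a transverse frame if the location is clean, and an empty ball otherwise. For large $m$, a block keeps a proportion at least $e^{-2\varrho bm}$ of the length.

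Fix a large $J$ and put $T=NJ$. Start in a marked ball, run $J$ blocks, and continue until the location is clean. At that moment keep, in each piece, one segment in a marked ball of each type.

During $6T$ iterates we stay $o(1)$-close in $\hat M$ to one orbit of $f$. By the smallness of $\chi$, the blocks starting in empty balls number at most $J/4$, and so few that the product of their factors $\Lambda^{6N}$ is at most $e^{bmJ/4}$. Hence there are at most $2J$ blocks, the total time is in $[T,6T]$, and the total derivative has $r_j\ge e^{bmJ/2}$.

Put $\gamma=bm/(12N)$. For each type we have kept a proportion at least $e^{-48\varrho\gamma T}$. Each final segment comes from a subsegment of relative length at most $e^{-cn/4}$, where $n$ is the total time. The scale $\delta(\cdot)$ has changed by a factor at most $e^{2\max|\Phi|}\Lambda^{\vartheta n}$. After replacing $\varrho$ by $\varrho/50$, these are the estimates required in (B2) and (B3).

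\subsection{Staying away from short periodic orbits}

We must remain in the region where the balls were built. Let $p\in\Per_N\cap K(f)$; it is not a sink. Near its orbit take $C^1$ coordinates $(x_s,x_u)$ which straighten the invariant manifolds, with Euclidean norms such that $f$ multiplies $|x_u|$ by at least some $\mu>1$.

For a segment, let $\mathsf u$ be the minimum of $|x_u|$ on it. By convexity, on one half of each piece some unit linear form of $x_u$ is at least $\mathsf u$. In these charts we pick the full ball in that half, and choose its vector $v$ so as to increase this form. Then each full ball increases $\mathsf u$ by a definite multiple of the local scale. The initial marked ball decreases it by at most $C'\delta(z)$, where $C'$ is independent of $T$.

A full ball is met after a time bounded independently of $T$. So if the whole procedure takes place in these charts and $T$ is large, the final value satisfies
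$$\mathsf u'\ \ge\ \max\big(\mu^T(\mathsf u-C'\delta(z)),\ \mu^{T/2}\delta(z)/C'\big)\ \ge\ \mathsf u+\delta(z).$$

Fix a small $\rho$, and then a small $c_1$. We only admit starting segments which avoid $\mathcal D=\{|x_s|\le\rho,\ |x_u|\le c_1\delta\}$. If a final segment met $\mathcal D$, the starting one would have $\mathsf u\le c_1\delta$. It would then have a point with $|x_s|>\rho$, so $\delta(z)>2c_1\delta$, contradicting the inequality above. Hence final segments are admitted too, with a margin. All segments therefore stay at distance at least $\delta/C$ from $\Per_N$.

\subsection{End of the proof of Proposition \ref{p.boxes}}

Take as boxes those whose axis is an admitted segment in a marked ball. Declare a box terminal if it is outside a small fixed neighborhood of $K(f)$. The selected subsegments of the axis define the slices. If $\beta$ is small in terms of $T$, they lie in the neighborhoods given by ($*$), so (B1) holds for $g$.

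The axis of a slice, which we take slightly longer than above, is mapped to a segment passing near the center of a marked ball. Divide this segment into $12^{d-1}$ layers. Fill each layer with a lattice of disjoint boxes of transverse period $3\beta\ell'$, using a different offset in each layer, from a grid of mesh $\beta\ell'/4$. If $\alpha$ and $\xi$ are small, the image of a curve of $Q$ has almost constant transverse position along these layers. So it runs through $\frac13Q'$ for one of the boxes. Its slope is less than $\alpha$, because $r_1\ge e^{\gamma T}$. This gives (B4).

The same filling of the marked balls gives (B5). Here $M_0$ is the set of clean points outside $\Per_N$ and outside the discs $\{|x_s|\le\rho,\ x_u=0\}$. Every orbit is clean infinitely often, and the stable manifolds of these discs have zero volume.

All these conditions hold with a margin. So we may replace each box by one from a fine finite net, adjusting the maps $A_s$ slightly, and take for $\cU$ a small neighborhood of $g$. \qed

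\section{Every curve escapes}\label{s.escape}

\begin{prop}\label{p.escape}
If $T$ is large and $\xi$ is small, there is $h\in\cU$ such that no curve of a box is contained in $K(h)$.
\end{prop}

The idea is as follows. If unstable discs of dimension $j$ lie in $K(h)$, the next direction cannot be contracted, by \eqref{e.hole}. A small perturbation makes it expanding. By descending induction, the discs of dimension $j+1$ have holes. A last perturbation moves the discs of dimension $j$ into these holes.

\subsection{Chains}

A \emph{chain} for $h$ is a sequence $(Q_k,D_k,\Gamma_k)_{k\in\ZZ}$. Here $D_k$ is a slice of $Q_k$ with time $n_k$, the box $Q_{k+1}$ is a successor of $D_k$, and $\Gamma_k\subset\frac13Q_k$ is a curve of $Q_k$ with $\Gamma_{k+1}\subset h^{n_k}(\Gamma_k\cap D_k)$. Chains form a compact space on which the shift acts.

A chain determines one orbit $x_k\in\Gamma_k$. By (B1) and (B2), this orbit has a dominated splitting into lines. Let $F_j$ be the sum of the $j$ strongest ones; it is close to $V_j(Q_k)$ at $x_k$. Let $\varphi_j$ be the logarithm of the expansion of $Dh^{n_0}(x_0)$ on $F_j/F_{j-1}$. When $F_j$ is uniformly expanded, $W_j(x_k)$ denotes the local strong unstable disc tangent to it.

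The \emph{past} of a chain consists of $(Q_k,\Gamma_k)_{k\le0}$ and $(D_k)_{k<0}$. A compact invariant set of chains is \emph{$q$-branching} if the past of each of its chains can be continued in the set through all but at most $q$ slices of $Q_0$.

Put $q=\lceil6\log\Lambda/\lambda\rceil+1$ and $q_0=4dq$. By (B2) and (B3), for large $T$ each non-terminal box has more than $dq_0+2$ slices of each type.

A \emph{system of level $j$} is a non-empty open set $\cV\subset\cU$, together with compact invariant sets of chains $Z(h)$, $h\in\cV$, possibly empty, such that:
\begin{itemize}
\item[(a)] $Z(h)$ is $jq_0$-branching;
\item[(b)] $F_j$ is expanded along $Z(h)$, and the discs $W_j(x_k)$ lie in $K(h)$; the rate and the size of the discs are uniform on $\cV$;
\item[(c)] if $h_n\to h$ in the $C^0$ topology inside $\cV$, limits of chains of $Z(h_n)$ belong to $Z(h)$.
\end{itemize}
In the situation of (c), the discs $W_j$ converge uniformly. Indeed, their limits form a backward invariant family of Lipschitz graphs over the planes $V_j$, and such a family is unique.

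The chains all of whose curves lie in $K(h)$ form a system of level $1$ on $\cU$. If some curve of a box lies in $K(h)$, then iterating it and taking a limit gives such a chain. So Proposition \ref{p.escape} follows from the next lemma.

\begin{lema}\label{l.system}
For every system, there is $h\in\cV$ with $Z(h)=\emptyset$.
\end{lema}

By (c), this is an open condition on $h$. We argue by descending induction on the level. If $j=d$, an ergodic measure on $Z(h)$ gives a repelling periodic orbit whose unstable manifold lies in $K(h)$. This is impossible for $h\in\mathcal G_0$. So assume that $j<d$.

\subsection{Expanding the next direction}

\begin{lema}\label{l.shift}
There are a non-empty open set $\cV'\subset\cV$ and $(j+1)q_0$-branching sets $Z'(h)\subset Z(h)$, $h\in\cV'$, which satisfy (c) and along which $F_{j+1}$ is uniformly expanded. Moreover $Z'(h)$ is empty only if $Z(h)$ is.
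\end{lema}

\begin{proof}
Fix a $C^2$ map $g\in\cV$. We choose $\theta$ small in terms of $g$, then $a\ll\theta$, and finally $\sigma$ small.

\emph{The perturbation.} For a hyperbolic periodic orbit $p$ of $g$ with unstable dimension $j$, let $\cO_p$ be the open set of chains of $Z(g)$ such that $W_j(x_0)$ meets $W^s(p)$ transversally. By Katok's theorem, an ergodic measure on $Z(g)$ with $\int\varphi_{j+1}<0$ charges some $\cO_p$. So, by compactness, there are $k_0$ and a finite union $\cP$ of such orbits with the following property. Writing $\cO=\bigcup_{p\subset\cP}\cO_p$, if no shift of a chain of $Z(g)$ lies in $\cO$, then
\begin{equation}\label{e.weak}
\text{its Birkhoff sums of $\varphi_{j+1}$ of length $k_0$ are at least $-ak_0/2$.}
\end{equation}
The set $\cO$ contains the chains with $x_0\in\cP$. So it contains those with $x_0$ in some closed neighborhood $\mathcal N$ of $\cP$.

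Let $\mathsf s$ be a smooth $1$-periodic function with $|\mathsf s|\le1$, $|\mathsf s'|\le1/\theta$, and $\mathsf s'=1$ outside the $\theta$-neighborhood of $\ZZ$. In the frame of each marked ball, put
$$\psi(y)=y+a\sigma\chi_0(y)\big(\mathsf s(y_1/\sigma),\dots,\mathsf s(y_d/\sigma)\big).$$
The cut-off $\chi_0$ is independent of $\sigma$. It is supported in the marked balls, vanishes near $\cP$, and equals $1$ near their concentric halves outside $\mathcal N$. Then $g_\sigma=g\circ\psi$ is in $\cV$ and tends to $g$ in the $C^0$ topology.

Call \emph{corridors} the sets of points of a marked ball where some coordinate is at distance less than $\theta\sigma$ from $\sigma\ZZ$. At points of the boxes outside the corridors and outside $\mathcal N$, we have $D\psi=(1+a)I$.

Let $Z'(h)$ be the largest $(j+1)q_0$-branching subset of $Z(h)$ whose points $x_k$ avoid the corridors. Unions and limits of such sets are again such sets. So $Z'$ is well defined and satisfies (c).

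\emph{The corridors can be avoided.} Take $h=g_\sigma$ and suppose that $Z(h)\neq\emptyset$. We continue the past of one of its chains. Write $\Gamma_k^i$ for the preimage of $\Gamma_k$ in $\Gamma_i$.

For nearby points $y,y'$ we have
$$h(y)-h(y')=Dg(y)(y-y')+O(|y-y'|^2+a\sigma).$$
Along an arc of initial length at least $\theta\sigma$, the relative errors are summable, since lengths grow geometrically. By domination, such arcs are thus expanded with distortion bounded by a constant $C_1$ depending only on $g$.

At step $k$, we \emph{treat} the first $q$ untreated indices $i\ge0$ with $|\Gamma_k^i|\le\sigma$, or all of them if there are fewer. Treating $i$ means forbidding the slices of $Q_k$ whose preimage in $\Gamma_k^i$ meets a corridor.

When $i$ is treated, $|\Gamma^i_k|\ge\sigma/C_2$, where $C_2$ depends only on $g$. Indeed, let $k'<k$ be the last step at which fewer than $q$ indices were treated, and let $i'$ be the first index left untreated then. We have $|\Gamma_{k'}^{i'}|>\sigma$ and $i-i'\ge q(k-k'-1)$. Increasing the upper index by $q$ multiplies the length by at least $e^{q\lambda T}\ge\Lambda^{6T}$. Up to the bounded distortion, this compensates for increasing the lower index by one.

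The curves are transverse to the frames. So the corridors meet $\Gamma_k^i$ in at most $2d$ intervals, of length $O(\theta\sigma)$. For small $\theta$, each is shorter than the preimage of any slice, and so meets at most two of these preimages. Thus at most $q_0$ slices are forbidden at each step, and every index is eventually treated.

The limits of shifts of the chains built in this way form a non-empty $(j+1)q_0$-branching set which avoids the corridors. The estimates involve only boundedly many iterates for given $\sigma$. So they hold for all $h$ near $g_\sigma$.

\emph{Expansion.} Choose $h_\sigma\in\mathcal G_0$ in this neighborhood, with $C^1$ distance to $g_\sigma$ tending to $0$ with $\sigma$. Consider a limit, as $\sigma\to0$, of chains of $Z'(h_\sigma)$. It belongs to $Z(g)$.

No shift of it lies in $\cO$. Otherwise a fixed iterate of a disc $W_j\subset K(h_\sigma)$ would be $C^0$-close to a disc transverse to $W^s_{loc}(p)$, for some $p\subset\cP$. Near $\cP$, the maps $h_\sigma$ converge to $g$ in the $C^1$ topology. By a degree argument, this iterate would meet every nearby disc parallel to the local stable manifold of the continuation of $p$. Its forward iterates would then accumulate on the whole unstable manifold, contradicting \eqref{e.hole}.

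So the limit chain avoids $\mathcal N$ and satisfies \eqref{e.weak}. Along the chains, $Dh_\sigma^{n_k}(x_k)$ converges to $(1+a)Dg^{n_k}$. Hence, for small $\sigma$, all Birkhoff sums of $\varphi_{j+1}$ of length $k_0$ on $Z'(h_\sigma)$ exceed $ak_0/4$. By (c), this persists on a neighborhood $\cV'$ of $h_\sigma$. We take $\cV'$ so small that the discs $W_{j+1}$ have a uniform size.
\end{proof}

\subsection{Moving the discs into the holes}

Let $Z^+(h)$ be the set of chains of $Z'(h)$ with $W_{j+1}(x_k)\subset K(h)$ for all $k$. Chains with the same past have the same global unstable manifolds. So $Z^+$ is a system of level $j+1$. By induction there is a $C^2$ map $g\in\cV'$ with $Z^+(g)=\emptyset$.

For no chain of $Z'(g)$ is $W_{j+1}(x_0)$ contained in $K(g)$, since a limit of its shifts would be in $Z^+(g)$. By compactness there is a small $\rho>0$ such that, for $h$ near $g$:
\begin{itemize}
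\item[-] $K(h)$ lies in the $\rho$-neighborhood $K_\rho$ of $K(g)$;
\item[-] for every chain of $Z'(h)$, some point of $W_{j+1}(x_0)$ is at distance at least $3\rho$ from $K(g)$.
\end{itemize}

Let $Q$ be a box of type $j$, and let $\kappa,\sigma>0$. Call $z$ a \emph{$Q$-target} if every $\alpha$-Lipschitz graph over $V_j(Q)$, of radius $\sigma$ and centered within $\kappa\sigma$ of $z$, contains a point whose $g$-orbit leaves $K_\rho$ before returning to a marked ball of type $j$.

\begin{lema}\label{l.target}
There is $\kappa>0$ such that the following holds for all small $\sigma$. Let $h=g\circ\psi$ be close to $g$, with $\psi$ supported in the marked balls of type $j$. If a chain of $Z'(h)$ has $Q_0=Q$ and $Q_k$ of type $0$ for all $k>0$, then there is a $Q$-target within $\sigma$ of $\psi(x_0)$.
\end{lema}

\begin{proof}
From $\psi(x_0)$ on, the orbit is an orbit of $g$. Let $\Lambda_k$ be its expansion on $F_{j+1}/F_j$ up to $x_k$. Take a point of $W_{j+1}(x_k)$ at distance at least $3\rho$ from $K(g)$, and let $z$ be its preimage under $g^{n_0+\dots+n_{k-1}}$.

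The two orbits converge exponentially backwards and $g$ is $C^2$, so nonlinear errors are summable. The weakest expansion in $F_{j+1}$ is comparable to $\Lambda_k$. Hence $|z-\psi(x_0)|\le C_3/\Lambda_k$, with $C_3$ uniform. Take the first $k$ with $C_3/\Lambda_k\le\sigma$; then $\sigma\Lambda_k$ is bounded.

By the graph transform, any graph as in the definition contains a point whose difference with the orbit of $z$ stays in the cone complementary to $F_j$ until $x_k$. In that cone the strongest expansion is also comparable to $\Lambda_k$. So the final distance is $O(\kappa\sigma\Lambda_k)$, which is less than $\rho$ for small $\kappa$. Both orbits follow the slices $D_i$, and so do not return to a ball of type $j$.
\end{proof}

Let $X_Q$ be the set of points of $Q$ within $\sigma$ of a $Q$-target. Fix $L_1$ large, and then $R\gg L_1$. Apply Lemma \ref{l.forest} to the sets $X_Q$, with the constant scale $R\sigma$, precision $\kappa/(100R)$, and an exponent $q_1$ fixed below. Let $k$ be the integer it provides.

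For each center $y$ with label $Q$, choose a $Q$-target $z$ within $\sigma$ of $y$. Let $\psi$ be supported in the balls $B(y,L_1\sigma)$, and equal to the translation by $z-y$ on $B(y,3\sigma)$. Then $h=g\circ\psi$ is $O(1/L_1)$-close to $g$. We claim that $Z'(h)=\emptyset$ when $\sigma$ is small. This will give $Z(h)=\emptyset$ and prove Lemma \ref{l.system}.

Suppose not. By branching, and taking a limit, there is a past in $Z'(h)$ with $Q=Q_0$ of type $j$ and all earlier boxes of type $0$. At each later step it has at least two continuations of type $0$. The corresponding points $x_0$ form a Cantor set $X\subset\Gamma_0$.

By bounded distortion for $g$, there is $C_4$ depending only on $g$ such that each point of $X$ has another at distance between $t/C_4$ and $t$, for every small $t$. This has two consequences.
\begin{itemize}
\item[-] For suitable $q_1=q_1(C_4)$, some arc of $\Gamma_0$ of length $k^{q_1}R\sigma/2$ contains $k$ points of $X$ which are $60R\sigma$ apart.
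\item[-] If $R\ge10C_4L_1$, each of these is within $R\sigma$ of a point of $X$ outside the support of $\psi$. By Lemma \ref{l.target}, such a point belongs to $X_Q$.
\end{itemize}

The past has type $0$, so $\Gamma_0$ is a strong unstable curve of $g$. These curves are uniformly $C^1$, so the arc is $o(\sigma)$-close to a geodesic segment. By Lemma \ref{l.forest}, $\Gamma_0$ passes within $\kappa\sigma$ of a center $y$ labelled $Q$. The disc $W_j(x_0)$ contains this part of $\Gamma_0$, so $\psi$ moves it to within $\kappa\sigma$ of a $Q$-target. Thus it contains a point whose $h$-orbit leaves $K_\rho\supset K(h)$. This contradicts (b). \qed

\section{The perturbation verifies the mechanism. Proof of Theorem A}\label{s.proof}

Fix $\eps>0$, and put
$$\Theta=10\log\Lambda/\lambda,\qquad\varrho=1/(10^3C_0\Theta).$$
Take the constants of Proposition \ref{p.boxes}, with $T$ large, and put $a=\gamma/(4C_0)$. Below, $C$ denotes constants depending on these data. The constants $L$ and $S$ introduced next are chosen before $U'$, $\xi$ and $\delta$. The region $U'$ is specified in section \ref{ss.first}.

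Let $h$ be given by Proposition \ref{p.escape}, and let $E=M\setminus K(h)$. By compactness there is $\rho_1>0$ such that every curve of a box passes through the center of a ball of radius $\rho_1$ contained in $E$, at distance at least $\rho_1$ from its ends.

\subsection{Cells}

Fix a family of disjoint starting boxes, and count time from them. Consider a sequence $\cc=(Q_0,D_0,Q_1,\dots,Q_k)$ of slices and successors, with cumulated times $0=m_0<\dots<m_k=n$. Its \emph{cell} is the set of points $y$ with $h^{m_l}(y)\in D_l$ for $l<k$ and $h^n(y)\in Q_k$. Its \emph{core} is the subset where
$$h^{m_l}(y)\in\big(\tfrac34-2^{l-k-2}\big)Q_l\quad\text{for all }l\le k .$$
Two cells are disjoint unless one sequence extends the other.

Extend the maps in (B1) to all of $\RR^d$, keeping $h-A_s$ $\xi$-Lipschitz. We now index the $A_s$ by the time $s<n$ along $\cc$. Let $\Sigma_s$ be the preimage at time $s$, under the extended maps, of $\{|y_1|\le\ell(Q_k)\}$.

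Put $e_s=A_{s-1}\cdots A_0\,e(Q_0)$. Let $u_s$ be the linear form with $u_s(e_s)=1$ whose kernel is sent to $\{y_1=0\}$ by $A_{n-1}\cdots A_s$. Let $\pi_s$ be the orthogonal projection onto this kernel, and put
$$\|v\|_s=\frac1L\,\max_{s\le s'\le n}e^{\gamma(s'-s)}\,\frac{|A_{s'-1}\cdots A_s\pi_sv|}{|e_{s'}|}.$$
By (B2), $|u_s|$ is comparable to $1/|e_s|$ and $\|v\|_s$ to $|\pi_sv|/(L|e_s|)$, with constants $C$. Note that the vertical direction is orthogonal to $\ker u_s$.

In these gauges the extended maps satisfy \eqref{e.step}, with contraction $e^{-\gamma}$ and error $C(1/L+L\xi)$. The faces of $\Sigma_s$ are Lipschitz graphs with constant $C(1/L+L\xi)$. Indeed, a difference vector outside the corresponding cone around $\ker u_s$ would stay outside it up to time $n$. We fix $L$ large and take $\xi$ small, so that Lemma \ref{l.boost} applies. Along an orbit, the height of the slabs changes by a factor $1+O(\xi)$ at each step, up to an overall constant. So
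\begin{equation}\label{e.height}
C^{-1}e^{-C\xi n}\le H/\bar H(\cc)\le Ce^{C\xi n},\qquad\text{where }\bar H(\cc)=2\ell(Q_k)/|e_n|.
\end{equation}

\begin{lema}\label{l.confine}
Fix $R>1$. Let $\xi$ be small, $n$ be large and $s\le n/\Theta$. Let $y$ be in the image of the core at time $s$, and let $y'\in\Sigma_s$ satisfy $|y'-y|\le R\,|e_s|H(y)$. Then:
\begin{itemize}
\item[(i)] $y'$ is in the image of the cell, and $h^{m_l-s}(y')\in(\frac34-2^{l-k-3})Q_l$ for all $l\le k$;
\item[(ii)] the vertical crossing through $y$ is mapped at time $n$ to a curve $\Gamma$ of $Q_k$, and $h^{n-s}(y')$ is within $e^{-\gamma n/4}\ell(Q_k)$ of $\Gamma$.
\end{itemize}
\end{lema}

\begin{proof}
We use the extended maps. For $m_l\ge s$, (B2) shows that the slab at time $m_l$ has Euclidean height at most $Ce^{-\lambda(n-m_l)/2}\ell(Q_l)$. By domination, the component of the difference of the two orbits transverse to $e_{m_l}$ is at most $C(Re^{-\gamma(m_l-s)/2}+\xi)$ times this height. For large $T$ and $n$, this is less than $2^{l-k-3}\beta\ell(Q_l)$.

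For $m_l<s$, the distance between the two orbits is at most
$$CR\,\Lambda^{2s}e^{-\lambda(n-s)+C\xi n}\ell(Q_l)\le e^{-\lambda n/2}\ell(Q_l),$$
which gives the same bound. So the transverse coordinates are as stated in (i). By (B4) and descending induction on $l$, the orbit of $y'$ passes through the slices $D_l$. It is therefore a true orbit of $h$.

The image of the vertical crossing has slope at most $C(e^{-\gamma(n-s)/2}+\xi)<\alpha$. Take the point of this crossing whose final coordinate $y_1$ is that of $y'$. Its difference with $y'$ stays in the narrow cone around $\ker u$, where the seminorm is contracted at rate $e^{-\gamma/2}$. With \eqref{e.height}, this gives (ii).
\end{proof}

We fix $R$ so large that the lemma covers all points of the slab at seminorm distance at most $30H$ from the image of the core. We say that such points are \emph{within $30H$ of the core}.

\subsection{Enlarging the escaping set}

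Put $t_0=0$ and $t_i=2^iS$ for $i\ge1$, where $S$ is a large constant. A cell has \emph{level $i$} if $k$ is the first index with $m_k\ge\Theta t_{i+1}$. Fix a last level $I$, very large in terms of $\rho_1$.

We shall define maps $\psi_s$ for $1\le s\le t_I$. For $t_i<s\le t_{i+1}$, the map $\psi_s$ is supported in the images at time $s$ of the cells of level $i$ whose last box is not terminal. A \emph{perturbed orbit} satisfies $y_s=\psi_s(h(y_{s-1}))$. It \emph{succeeds} if it has a point in $E$ after which it is no longer perturbed. Let $G_i$ be the set of points at time $t_i$ whose perturbed orbit succeeds.

\begin{prop}\label{p.induction}
The $\psi_s$ can be chosen with $\psi_s-\id$ being $O(\gamma)$-Lipschitz, so that the following holds. For each cell of level $i$, every crossing of $\Sigma_{t_i}$ which meets the image of the core has cost, for $G_i$, at least $H/2$ if $i<I$, and at least $e^{-2\varrho\gamma n}H$ if $i=I$.
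\end{prop}

\begin{proof}
We use descending induction, and need only consider crossings of cost at most $H$. By (S1), Lemma \ref{l.confine} applies to all their points. If the last box is terminal, the crossing lies in $G_i$ and (S2) concludes.

Let $i=I$. At time $n$ the crossing follows a curve of $Q_k$ within $e^{-\gamma n/4}\ell(Q_k)$. So it crosses, inside $E$, a layer of width $\rho_1/2$. The preimage of this layer is a slab of height at least $e^{-C\xi n}\rho_1H/(C\ell(Q_k))$. We conclude by (S2), as $I$ is large.

Now let $\cc$ have level $i<I$, and put $s=t_{i+1}$ and $n'=3\Theta s$. Its extensions of level $i+1$ have times less than $n'$. Their forms $u_s$ are exponentially close to that of $\cc$, and their seminorms are comparable to that of $\cc$.

We multiply the seminorms of $\cc$ by a factor which grows geometrically from $1$ at time $t_i$ to a suitable constant at time $s$. For large $S$, \eqref{e.step} still holds with contraction $e^{-\gamma/2}\le1-C_0a$. At time $s$, the cost of a path in the gauge of an extension is then at most four times its cost in the gauge of $\cc$. We measure costs in the latter.

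\smallskip
\emph{Claim. Let $\cc'$ be an extension of $\cc$, with time $n(\cc')$, which does not go beyond level $i+1$. Every crossing of $\Sigma_s(\cc')$ meeting the image of its core costs, for $G_{i+1}$, at least}
$$e^{-\varrho\gamma(4n'-n(\cc'))}\,\bar H(\cc').$$
\emph{For $\cc'=\cc$, it is enough that the crossing come within $10H$ of the core.}
\smallskip

If $\cc'$ has level $i+1$ or ends in a terminal box, this follows from the induction hypothesis or (S2), together with \eqref{e.height}. Otherwise we may assume that the cost is at most the height. By Lemma \ref{l.confine}, at time $n(\cc')$ the crossing runs very close to a curve $\Gamma$ of the last box.

By (B4), for each slice it then contains a crossing of the slab of a one-step extension $\cc''$. By Lemma \ref{l.confine}(i), this crossing lies in the image of the core of $\cc''$. These crossings are disjoint. By (B3), $\sum\bar H(\cc'')\ge e^{-\varrho\gamma T}\bar H(\cc')$, while $n(\cc'')\ge n(\cc')+T$. The claim follows by descending induction on the length of $\cc'$.

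Add to $G_{i+1}$ all the points of $\Sigma_s(\cc)$ which are not within $10H$ of the core. By the claim and (S2), the resulting set is $e^{-5\varrho\gamma n'}$-thick. Apply Lemma \ref{l.boost} at each of the $t_{i+1}-t_i\ge s/2$ preceding steps. Since
$$(1+a/4)^{s/2}\ge e^{15\varrho\gamma\Theta s}=e^{5\varrho\gamma n'},$$
we get a $\frac12$-thick set at time $t_i$.

Multiply each displacement by a cut-off equal to $1$ within $10H$ of the core and to $0$ beyond $20H$. By Lemma \ref{l.confine}, its support now lies in the image of the cell. It is $O(a)$-Lipschitz for $|\cdot|_*$. It is also $O(a)$-Lipschitz for the Euclidean norm, because it is orthogonal to $\ker u$ and $L$ is large. This defines the maps $\psi$ on this cell.

Finally, vertical moves do not change seminorm distances, and the dynamics contracts them up to the error in \eqref{e.step}. So a point starting within $4H$ of the core stays within $10H$ of it. Its orbit sees neither the cut-offs nor the added points. By (S1), this applies to all points of the crossings in the statement.
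\end{proof}

\subsection{The first iterates}\label{ss.first}

It remains to bring the volume of $W$ into the cells. Take a neighborhood as in (B5), a unit vector $e$, and the corresponding starting boxes. Divide the neighborhood into flat slabs orthogonal to $e$, of height $H=3H_0$. Use the gauge with $u=\langle e,\cdot\rangle$ and seminorm $1/\alpha_0$ times the distance to the line $\RR e$.

Cells of level $0$ have bounded time. So if $\alpha_0$ is small, a crossing of cost at most $H$ stays extremely close to a vertical segment for that time. By (B5) and (B4), it contains a crossing, inside the core, of the slab of a cell which has level $0$ or ends in a terminal box. By Proposition \ref{p.induction}, $G_0$ is $\theta_0$-thick. The constants $\alpha_0$ and $\theta_0$ do not depend on $U'$, $\xi$ or $\delta$.

Apply Lemma \ref{l.boost} with $g=\id$ and a very small parameter $a_0$. Going backwards, multiply the seminorm by $(1-C_0a_0)^{-1}$ at each step. After $k_1=O(a_0^{-1}\log(1/\theta_0))$ steps the thickness is $1/2$, and the seminorm has grown by a factor independent of $a_0$. So, for small $a_0$, the $k_1$ displacements are $\eps$-Lipschitz in the Euclidean norm. Because of the error allowed in \eqref{e.step}, we may also prescribe the vertical direction at each step, within some angle $\alpha_1>0$ of $e$.

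Choose $t_*$ such that any $t_*$ unit vectors include $k_1$ within $\alpha_1$ of one of them. For almost every $x\in K(f)\cap W$ there is $n_x\ge t_*$ with $f^{n_x}(x)\in M_0$. For $1\le t\le n_x$, let $v_t$ be a unit vector at $f^{n_x}(x)$ of least image under $Df^{t-n_x}$. Select $k_1$ of these vectors close to some $e$, and use them, in the order of their times, as the vertical directions.

A map $\id+\phi\,v_t$, conjugated by the linear map $A=Df^{n_x-t}(f^t(x))$, has a displacement with Lipschitz constant at most
$$|A^{-1}v_t|\cdot\mathrm{Lip}(\phi)\cdot\|A\|=\mathrm{Lip}(\phi).$$
So each of the $k_1$ maps can be applied at its own earlier time $t$, by a $2\eps$-Lipschitz displacement. This holds on any ball $W_x$ around $x$ so small that the first $n_x$ iterates are almost affine.

By Vitali's theorem, choose finitely many disjoint closed balls $W_x\subset W$ of this kind. We take their union to differ from $K(f)\cap W$ by less than $1/100$ of its volume. All their iterates are pairwise disjoint. So there is a trapping region $U'$ which contains the sets $f^{n_x}(W_x)$ and whose closure avoids their earlier iterates. This is the region we use. We then take $\xi$ and $\delta$ small, so that $h$ is also almost affine along these first iterates.

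We keep only the starting boxes inside $h^{n_x}(W_x)$. Near the boundary of this set we add points to $G_0$ and cut off the displacements, as in the proof of Proposition \ref{p.induction}. This affects a volume tending to $0$ with $\delta$. By (S2), at least a third of the volume of each $W_x$ now has a successful perturbed orbit.

\subsection{Proof of Theorem D}

All the maps built in this section are supported in the sets $h^t(W_x)$, for $t$ less than some $t^*$. These sets are pairwise disjoint. So the maps combine into a single homeomorphism $\psi$, with $\psi-\id$ being $O(\eps)$-Lipschitz and of size $O(\delta)$. The perturbed orbits are orbits of $\psi\circ h$.

A successful orbit either meets $O$ or is outside $K(h)$ at time $t^*$. This condition is open under $C^0$-small changes of $\psi$. So we can smooth $\psi$, keeping its support in $\bigcup_{t<t^*}h^t(W)$, and lose an arbitrarily small volume of such points.

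Let $g$ be the resulting diffeomorphism; it is $O(\eps)$-close to $f$. It coincides with $h$ on the trapping region $h^{t^*}(U)$, and so $K(g)$ coincides with $K(h)$ there. Hence the successful points are outside $K(g)$. Finally, for small $\delta$, the set $K(g)$ lies in an arbitrarily small neighborhood of $K(f)$. This gives $\Leb(K(g)\cap W)\le\frac34\Leb(K(f)\cap W)$. \qed

\subsection{Proof of Theorem A}

Fix a countable basis of balls. Let $W$ run over their closures, $O$ over their finite unions, and $O'\subset O$ over finite unions of their closures. The maps $g\mapsto\Leb(K(g)\cap W)$ are upper semicontinuous, and the closure of the set of sinks is lower semicontinuous. Let $\mathcal G\subset\mathcal G_0$ be the residual set of common continuity points.

Let $f\in\mathcal G$, and suppose that $O$ contains the closure of the sinks of $f$. Then no diffeomorphism near $f$ has a sink near $K(f)$. By Franks' lemma, there is $c>0$ such that every periodic orbit near $K(f)$ has largest exponent at least $c$. By (G3) and the upper semicontinuity of this exponent, the same holds for all invariant measures on $K(f)$.

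Theorem D and continuity now give $\Leb(K(f)\cap W)=0$ whenever $W\subset U\setminus f(\overline U)$ for a trapping region $U$. So $K(f)\setminus R(f)$ has zero volume.

Let $x\notin R(f)$ be a point whose orbit avoids these countably many null sets. Assume that $\omega(x)$ does not meet the closure of the sinks. Suppose that $z\dashv y$ with $z\in\omega(x)$ and $y\notin\omega(x)$. Choose $O'\ni y$, and $O\supset O'$ containing the closure of the sinks, with $\overline O\cap\omega(x)=\emptyset$. Then $f^n(x)\in K(f)\setminus R(f)$ for large $n$, a contradiction. So the chain-transitive set $\omega(x)$ is closed under $\dashv$. It is therefore a quasi-attractor. \qed

\subsection{Proof of the corollaries}

If $U$ contains finitely many sinks, an $\omega$-limit set in $U$ which meets the closure of the sinks is itself a sink. If $f$ contracts volume in $U$, the invariant set $R(f)\cap U$ has zero volume. This proves Corollary B.

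For Corollary C, a sink is a Milnor attractor, so we may assume that $U$ contains none. If $R(f)=M$, then $M$ is a single class, and it contains a Milnor attractor by \cite[Lemma 1]{Mi}. Otherwise $U\setminus R(f)$ has positive volume, since $M$ is connected. By Corollary B and countability, there is a quasi-attractor $Q\subset U$ with $\omega(x)=Q$ on a set of positive volume. These points are not in the basin of any proper compact invariant subset of $Q$. So $Q$ is a Milnor attractor. The last assertion follows from Corollary B in the same way. \qed

\begin{thebibliography}{ABC}

\bibitem[ABC]{ABC} F. Abdenur, C. Bonatti and S. Crovisier, Nonuniform hyperbolicity for $C^1$-generic diffeomorphisms, \emph{Israel J. Math.} {\bf 183} (2011).

\bibitem[ACP]{ACP} G. Alberti, M. Cs\"ornyei and D. Preiss, Structure of null sets in the plane and applications, \emph{European Congress of Mathematics}, EMS (2005).

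\bibitem[AS]{AS} N. Alon and J. Spencer, \emph{The probabilistic method}, Wiley.

\bibitem[A]{A} A. Araujo, \emph{Exist\^encia de atratores hiperb\'olicos para difeomorfismos de superf\'icie}, Thesis, IMPA (1987).

\bibitem[AO]{AO} A. Arbieto and D. Obata, On attractors and their basins, \emph{Involve} {\bf 8} (2015).

\bibitem[AB]{AB} A. Avila and J. Bochi, A generic $C^1$ map has no absolutely continuous invariant probability measure, \emph{Nonlinearity} {\bf 19} (2006).

\bibitem[BDQ]{BDQ} S. Bednarski, J. DeWitt and A. Quas, Effective gaps between singular values of non-stationary matrix products subject to non-degenerate noise, arXiv:2507.04058.

\bibitem[BC]{BC} C. Bonatti and S. Crovisier, R\'ecurrence et g\'en\'ericit\'e, \emph{Invent. Math.} {\bf 158} (2004), 33--104.

\bibitem[BCW]{BCW} C. Bonatti, S. Crovisier and A. Wilkinson, The $C^1$ generic diffeomorphism has trivial centralizer, \emph{Publ. Math. IH\'ES} {\bf 109} (2009).

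\bibitem[BLY]{BLY} C. Bonatti, M. Li and D. Yang, On the existence of attractors, \emph{Trans. Amer. Math. Soc.} {\bf 365} (2013), 1369--1391.

\bibitem[Bo]{Bo} R. Bowen, A horseshoe with positive measure, \emph{Invent. Math.} {\bf 29} (1975).

\bibitem[C]{C} S. Crovisier, Dynamics of $C^1$-diffeomorphisms: global description and prospects for classification, arXiv:1405.0305.

\bibitem[CP]{CP} S. Crovisier and R. Potrie, Robust transitivity versus trapping regions for partially hyperbolic diffeomorphisms, arXiv:2607.04496.

\bibitem[CPS]{CPS} S. Crovisier, R. Potrie and M. Sambarino, Finiteness of partially hyperbolic attractors with one-dimensional center, arXiv:1706.08684.

\bibitem[CYZ]{CYZ} S. Crovisier, D. Yang and J. Zhang, Empirical measures of partially hyperbolic attractors, arXiv:1811.12472.

\bibitem[F]{F} J. Franks, Necessary conditions for stability of diffeomorphisms, \emph{Trans. Amer. Math. Soc.} {\bf 158} (1971).

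\bibitem[HPS]{HPS} M. Hirsch, C. Pugh and M. Shub, \emph{Invariant manifolds}, Lecture Notes in Math. {\bf 583} (1977).

\bibitem[H]{H} M. Hurley, Attractors: persistence, and density of their basins, \emph{Trans. Amer. Math. Soc.} {\bf 269} (1982), 247--271.

\bibitem[Ka]{Ka} A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, \emph{Publ. Math. IH\'ES} {\bf 51} (1980).

\bibitem[Ku]{Ku} J. Kulesza, Zero-dimensional covers of finite dimensional dynamical systems, \emph{Ergodic Theory Dynam. Systems} {\bf 15} (1995).

\bibitem[Ma]{Ma} R. Ma\~n\'e, An ergodic closing lemma, \emph{Ann. of Math.} {\bf 116} (1982).

\bibitem[Mi]{Mi} J. Milnor, On the concept of attractor, \emph{Comm. Math. Phys.} {\bf 99} (1985), 177--195.

\bibitem[Po]{Po} R. Potrie, Wild Milnor attractors accumulated by lower dimensional dynamics, arXiv:1106.3741.

\bibitem[Pu]{Pu} C. Pugh, The closing lemma, \emph{Amer. J. Math.} {\bf 89} (1967).

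\bibitem[PS]{PS} E. Pujals and M. Sambarino, Homoclinic tangencies and hyperbolicity for surface diffeomorphisms, \emph{Ann. of Math.} {\bf 151} (2000), 961--1023.

\bibitem[SW]{SW} Y. Solomon and B. Weiss, Dense forests and Danzer sets, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 49} (2016).

\end{thebibliography}
\end{document}
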